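\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Cv}{\mathbb{C}_v}
\newcommand{\Kb}{\overline{K}}
\newcommand{\PP}{\mathbf{P}}

\title{On the factorization of iterates of almost all polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an indecomposable polynomial of degree $d$ over a number field $K$. Suppose that at some prime of residue characteristic greater than $d$, the map $f$ has a non-repelling cycle but does not have potentially good reduction. We prove, unconditionally, that the number of irreducible factors of $f^n(x)-\alpha$ is bounded in $n$ for every non-periodic $\alpha$. For example, this holds if $f\in\mathbb{Z}[x]$, $d\geq3$, and some prime $p>d$ divides the leading coefficient but not the next one. Thus the eventual stability conjecture of Jones and Levy holds at every basepoint for $100\%$ of the integer polynomials of each degree $d\geq3$. For the same polynomials we obtain a Hilbert irreducibility theorem along backward orbits, density zero for the prime divisors of forward orbits, and Sookdeo's conjecture on integral points.
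\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a number field, let $f\in K[x]$ have degree $d\geq2$, and let $\alpha\in K$. The pair $(f,\alpha)$ is \emph{eventually stable} if the number of irreducible factors of $f^n(x)-\alpha$ in $K[x]$ is bounded independently of $n$. Jones and Levy \cite[Conjecture 1.2]{JL} conjectured that this holds, even for rational functions, whenever $\alpha$ is not periodic; see also \cite[\S19]{Trends}. The property is a basic input to finite index theorems for arboreal representations \cite{BT}, to the study of primes dividing orbits \cite{HJM}, and to the study of integral points in backward orbits \cite{Soo}. Tucker and Zhu \cite{TZ} recently observed that $(x^6,-1)$ is a counterexample, so some special maps must be excluded. For a typical polynomial the conjecture has remained open.

Most known cases come from variants of Eisenstein's criterion, which tie $\alpha$ to $f$ at some prime \cite{HJM,Ing,JL}. The main result covering all basepoints is \cite[Theorem 1.3]{JL}, where $d$ is a power of $p$ and $f$ has good, purely inseparable reduction above $p$; see \cite{GJ,Mel} for recent work in that setting. For $x^2+1/c$ see \cite{DHJ}. Assuming the $abc$-conjecture, Hindes \cite{Hin} treats $x^d+c$ for many large $d$. Here we prove the conjecture for almost all polynomials and all basepoints, with no unproved hypothesis.

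In what follows, $O_f^-(\alpha)=\bigcup_{n\geq0}f^{-n}(\alpha)\subset\Kb$, and $f$ is \emph{indecomposable} if it is not a composition of two polynomials in $\Kb[x]$ of degree at least $2$. We call a finite place $v$ of $K$ \emph{mixed} for $f$ if the following conditions hold:
\begin{enumerate}
\item the residue characteristic of $v$ is greater than $d$;
\item $f$ does not have potentially good reduction at $v$; that is, no affine conjugate of $f$ over $\Cv$ has integral coefficients and unit leading coefficient;
\item there are $\xi\in\Kb\subset\Cv$ and $q\geq1$ with $f^q(\xi)=\xi$ and $|(f^q)'(\xi)|_v\leq1$.
\end{enumerate}

\begin{thm}\label{thm:main}
Let $K$ be a number field, let $f\in K[x]$ be an indecomposable polynomial with a mixed place, and let $\alpha\in K$. Then $f(x)-\beta$ is irreducible over $K(\beta)$ for all but finitely many $\beta\in O_f^-(\alpha)$. In particular, if $\alpha$ is not periodic, then $(f,\alpha)$ is eventually stable.
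\end{thm}

\begin{rem}
The hypotheses do not involve $\alpha$ and survive finite extensions of $K$, so the theorem covers every algebraic basepoint. Indecomposability is automatic if $d$ is prime, and (3) is automatic if $f$ has a periodic critical point in $\Kb$.
\end{rem}

\begin{rem}
We do not settle the conjecture for all non-special maps. Monic polynomials with integral coefficients have no mixed place, and neither does $x^d+c$. So Theorem \ref{thm:main} complements \cite{Hin} and \cite{JL} and does not contain them. We also do not treat rational functions.
\end{rem}

Mixed places are easy to find. Say that $f=a_dx^d+\dots+a_0$ satisfies $(\ast)$ if $d\geq3$ and there is a place $v$ of residue characteristic greater than $d$ such that
\[
|a_d|_v<1,\qquad |a_{d-1}|_v=1,\qquad |a_i|_v\leq1\ \text{ for all }i. \tag{$\ast$}
\]
For instance, $5x^3+x^2+bx+c$ satisfies $(\ast)$ for all $b,c\in\mathbb{Z}$.

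\begin{cor}\label{cor:density}
If $f$ satisfies $(\ast)$, then $f$ is indecomposable and has a mixed place. Hence $(f,\alpha)$ is eventually stable over $K(\alpha)$ for every non-periodic $\alpha\in\Kb$. For each $d\geq3$, the polynomials satisfying $(\ast)$ have density one among those of degree $d$ in $\mathcal{O}_K[x]$, ordered by the largest archimedean absolute value of a coefficient.
\end{cor}

For these polynomials we can also determine Galois groups. Write $[S_d]^k$ for the $k$-fold iterated wreath product of $S_d$.

\begin{thm}\label{thm:galois}
Suppose that $f\in K[x]$ satisfies $(\ast)$, and let $\alpha\in K$ and $k\geq1$. Then $\Gal\big(f^k(x)-\beta\,/\,K(\beta)\big)\cong[S_d]^k$ for all but finitely many $\beta\in O_f^-(\alpha)$.
\end{thm}

Our first application concerns forward orbits. For $b\in K$, let $\mathcal{P}(f,\alpha,b)$ be the set of primes $\mathfrak{q}$ of $K$ such that $0<\ord_{\mathfrak{q}}(f^n(b)-\alpha)<\infty$ for some $n\geq0$.

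\begin{cor}\label{cor:primes}
Suppose that $f\in K[x]$ satisfies $(\ast)$ and that $\alpha\in K$ is not periodic. Then $\mathcal{P}(f,\alpha,b)$ has natural density zero for every $b\in K$.
\end{cor}

The second is a case of \cite[Conjecture 1.2]{Soo}. Let $S$ be a finite set of places containing the archimedean ones, and let $\gamma\in K$. Write $\mathcal{O}_{S,\gamma}$ for the set of $\beta\in\Kb$ whose reduction in $\mathbb{P}^1$ differs from that of $\gamma$ at every prime of $K(\beta)$ not above $S$.

\begin{cor}\label{cor:integral}
Let $f$ be as in Theorem \ref{thm:main}. Then $O_f^-(\alpha)\cap\mathcal{O}_{S,\gamma}$ is finite for all $S$, all $\alpha\in K$ and all non-preperiodic $\gamma\in K$.
\end{cor}

The proof of Theorem \ref{thm:main} goes as follows. At a mixed place, a suitable element $g$ of inertia permutes the branches of $f^{-1}$ nontrivially over a certain thin union of discs $H$. If $f(x)-\beta$ is reducible, then $\beta$ lifts to a $K(\beta)$-point on an auxiliary curve. Equidistribution on that curve forces $g$ to move a fixed proportion of the conjugates of $\beta$ lying in $H$. On the other hand, $K(\beta)$ is the top of a tower, and $g$ can begin to act only at one of the at most $\log_2[K(\beta):K]$ steps where the tower grows. A relative form of equidistribution shows that these steps account for too few conjugates.

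Several ingredients have precedents. Lemma \ref{lem:equi} is a variant of the equidistribution theorems of \cite{BR,FRL}. We prove it by the determinant method \cite{BP,HB}, with a basis built from iterates as in \cite{Bak}. The nested discs are those of \cite{Kiwi}. Pottmeyer \cite{Pot} plays small height against bounded ramification, and Kadets \cite{Kad} uses ramification along chosen branches of a preimage tree to build large Galois groups.

\section{Proofs}

Fix $f$, a point $\alpha\in K$, a mixed place $v$ of residue characteristic $p$, and an integer $k\geq1$. Fix $\Kb\subset\Cv$ and write $|\cdot|=|\cdot|_v$. Our conclusions descend from finite extensions of $K$, so we may assume that $\xi\in K$. The letters $C$ and $c$ denote positive constants that may change from line to line. They and all implied constants depend only on $K,f,\alpha,v,k$.

We use the following facts from \cite[Chapter 3]{Ben}. A polynomial with Taylor coefficients $c_i$ at $z_0$ maps the closed disc of radius $\rho$ about $z_0$ onto a closed disc of radius $\max_{i\geq1}|c_i|\rho^i$. Its degree there is the largest $i$ attaining the maximum. The preimage of a closed disc is a finite disjoint union of closed discs, each mapping onto it.

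Let $a_d$ be the leading coefficient of $f$ and put $r_*=|a_d|^{-1/(d-1)}$. Choose $r\in|K^\times|$ with $r>\max\{1,r_*,|\alpha|\}$ such that $|f(z)|=|a_d||z|^d$ whenever $|z|\geq r$. Put $B_0=\{z\in\Cv:|z|\leq r\}$. Then $f^{-1}(B_0)\subsetneq B_0$, and
\begin{equation}\label{eq:escape}
\log|f^i(z)|=\log r_*+d^i\log(r/r_*)\geq c\,d^i\qquad\text{if }|z|=r.
\end{equation}
The discs making up $f^{-R}(B_0)$ are the \emph{discs of depth $R$}. Each disc of depth $R+1$ is strictly contained in a disc of depth $R$. It is also mapped by $f$ onto a disc of depth $R$, and we say that it lies \emph{over} this image. A \emph{set of depth $R$} is a union $U$ of discs of depth $R$. We put
\[
\mu(U)=d^{-n}\,\#\{x\in U: f^n(x)=z\},
\]
counted with multiplicity; this does not depend on $n\geq R$ or on $z\in B_0$. For $R'\geq R$ we identify $U$ with the set $U\cap f^{-R'}(B_0)$ of depth $R'$, and we perform set operations at a common depth.

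\begin{lem}\label{lem:discs}
The following statements hold.
\begin{enumerate}
\item If $U$ has depth $R$, if $U'$ has any depth, and if $i\geq R$, then $\mu(U\cap f^{-i}U')=\mu(U)\mu(U')$. In particular, $\mu$ is $f$-invariant.
\item There is $\theta\in(0,1)$ such that $\mu(B)\leq C\theta^R$ for every disc $B$ of depth $R$.
\item $f$ is injective on every disc that contains no critical point.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), note that $f^i$ maps $U\cap f^{-i}(B_0)$ onto $B_0$ with degree $d^i\mu(U)$, and count preimages.

For (2), suppose first that there is only one disc of each depth. These discs contain $\xi$, and their radii satisfy $r_R=|a_d|r_{R+1}^d$. So they shrink to a totally invariant disc of radius $r_*$. Moving this disc to the unit disc gives good reduction, a contradiction. Hence there are at least two discs of some depth $R_0$, and each has measure at most some $\theta_0<1$. By (1), a disc of depth $jR_0$ has measure at most $\theta_0^j$.

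For (3), suppose that $f$ has degree $m$ on a disc. Since $m\leq d<p$, the Newton polygon shows that $f'$ has $m-1$ zeros there.
\end{proof}

The group $\Gal(\Kb_v/K_v)$ acts on $\Cv$ and permutes the discs of each depth, compatibly with $f$ and with inclusion. The non-repelling cycle makes this action highly ramified.

\begin{lem}\label{lem:inertia}
There is $\sigma\in\Gal(\Kb_v/K_v)$ such that, for every $s\geq1$, the element $g=\sigma^{(d!)^s}$ has the following properties:
\begin{enumerate}
\item $g$ fixes every disc of depth at most $s$;
\item $g$ fixes every $\beta\in O_f^-(\alpha)$ with $[K(\beta):K]\leq2^s$;
\item $g$ moves some disc of depth at most $Cs$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\sigma$ be an element of inertia that maps to a topological generator of tame inertia. At most $d$ discs lie over a given disc. So the length of the $\sigma$-orbit of a disc of depth $i$ is a product of $i$ integers, each at most $d$. This gives (1). Likewise, the orbit length of $\beta$ in (2) has no prime factor above $d$, and it is at most $2^s$. Hence it divides $(d!)^s$.

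For (3), put $F=f^q$ and write $F(\xi+z)=\xi+\sum_{j\geq1}c_jz^j$. Let $D_i$ be the disc of depth $iq$ containing $\xi$, and let $\rho_i$ be its radius. The degree of $F\colon D_{i+1}\to D_i$ is non-increasing in $i$, so it has a constant value $m$ for $i\geq i_0$. For such $i$ we have $\rho_i=|c_m|\rho_{i+1}^m$. If $m=1$, then $|c_1|>1$, contrary to the choice of $\xi$. So $m\geq2$, and $\rho_i$ decreases to $\rho=|c_m|^{-1/(m-1)}$. Thus $F$ has degree $m$ on every disc about $\xi$ with radius in $(\rho,\rho_{i_0+1}]$. It follows that $F$ preserves the closed disc of radius $\rho$ about $\xi$, and that
\[
|F(\xi+z)-\xi|/\rho=(|z|/\rho)^m\qquad\text{for }\rho<|z|\leq\rho_{i_0+2}.
\]

Since $\mu(D_i)\to0$, the disc $D_{i_0+2}$ contains a disc $E_0$, of some depth $i_1q$, with $\xi\notin E_0$. Choose $b_0\in E_0\cap\Kb$; then $|b_0-\xi|>\rho$. Choose inductively $b_j\in D_{i_0+2}$ with $F(b_j)=b_{j-1}$. Then $b_j$ lies in a disc $E_j$ of depth $(i_1+j)q$ with $\xi\notin E_j$. Normalizing $\ord(K_v^\times)=\mathbb{Z}$, we have
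\[
\ord(b_j-\xi)=u-w/m^j
\]
for fixed rational numbers $u$ and $w\neq0$. Let $\ell$ be a prime factor of $m$. As $m$ is a product of degrees of $f$ on discs, $\ell\leq d<p$. For some integer $j_0$, the denominator of $\ord(b_j-\xi)$ is divisible by $\ell^{j-j_0}$ for all $j\geq j_0$.

By the choice of $\sigma$, the unit $\sigma(b_j-\xi)/(b_j-\xi)$ reduces to a root of unity whose order is the prime-to-$p$ part of this denominator. If $\sigma^i$ fixes $E_j$, then $|\sigma^i(b_j)-b_j|<|b_j-\xi|$, and so $\ell^{j-j_0}$ divides $i$. Since $\ell^{ds+1}$ does not divide $(d!)^s$, the element $g$ moves $E_j$ for $j=j_0+ds+1$.
\end{proof}

Next we construct the thin set mentioned in the introduction. For $g$ as above and $R\geq s$, let $V$ be the union of the discs of depth $R$ that contain a critical value of $f^k$. Let $H$ be the union of the other discs $E$ of depth $R$ such that $g$ fixes $E$ but moves some disc over $E$. Put
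\[
H^+=H\cup V,\qquad H'=H\setminus\bigcup_{i=1}^Rf^{-i}(H^+),\qquad h=\mu(H).
\]
Every critical value of $f$ is a critical value of $f^k$. So if $E$ is not contained in $V$, each disc over $E$ maps bijectively to $E$, by Lemma \ref{lem:discs}(3). Consequently,
\begin{equation}\label{eq:trigger}
\text{if $g$ fixes $y\in f^{-R}(B_0)$ and moves a point of $f^{-1}(y)$, then $y\in H^+$.}
\end{equation}

\begin{lem}\label{lem:thin}
For all large $s$, we can choose $R$ with $s\leq R\leq Cs$ so that
\[
e^{-Cs}\leq h\leq e^{-cs},\qquad \mu(H^+)\leq2h,\qquad \mu(H')\geq h/(4R).
\]
\end{lem}

\begin{proof}
Let $m_R$ be the measure of the union of the discs of depth $R$ moved by $g$. Let $J_R$ be the union of the moved discs of depth $R+1$ that lie over a fixed disc. A disc over a moved disc is moved, so $m_{R+1}=m_R+\mu(J_R)$. Also $m_s=0$.

Suppose that $R\geq s$ and that $B$ is a disc of $J_R$. Then $B$ and $gB$ have the same image and lie in the same disc of depth $s$. That disc therefore contains a critical point. Hence $\mu(J_R)\leq C\theta^s$ and $m_R\leq CR\theta^s$. Each disc $E$ of $H$ has over it a disc of $J_R$ of measure $\mu(E)/d$, so $h\leq d\mu(J_R)\leq e^{-cs}$.

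By Lemma \ref{lem:inertia}, there is $R_1$ with $s<R_1\leq Cs$ and $m_{R_1}\geq d^{-R_1}$. Choose $R_0$ with $s\leq R_0\leq Cs$ and $\theta^{R_0}\leq d^{-2R_1}$. For large $s$ we have $m_{R_0}\leq1/2$. A fixed disc of depth $R_0+R_1$ lies in a fixed disc of depth $R_0$, and $f^{R_0}$ maps it to a fixed disc of depth $R_1$. So Lemma \ref{lem:discs}(1) gives
\[
1-m_{R_0+R_1}\leq(1-m_{R_0})(1-m_{R_1}).
\]
Therefore some $R\in[R_0,R_0+R_1)$ has $\mu(J_R)\geq d^{-R_1}/(2R_1)$, and we take this $R$. Now $J_R\subset f^{-1}(H^+)$ and $\mu(V)\leq Cd^{-2R_1}$. For large $s$ it follows that
\[
h\geq d^{-R_1}/(4R_1)\qquad\text{and}\qquad\mu(V)\leq h/(4R^2).
\]

It remains to bound $\mu(H')$. Put $S_j=\bigcup_{i=0}^jf^{-i}H$ and $u_j=\mu\big(H\setminus\bigcup_{i=1}^jf^{-i}H\big)$. The $u_j$ are non-increasing, and $\mu(S_j)=u_0+\dots+u_j$ by invariance. Since $S_{2R-1}\supset H\cup f^{-R}S_{R-1}$, Lemma \ref{lem:discs}(1) gives
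\[
Ru_R\geq\mu(S_{2R-1})-\mu(S_{R-1})\geq h\big(1-\mu(S_{R-1})\big)\geq h(1-Rh)\geq h/2.
\]
Thus $\mu(H')\geq u_R-R\mu(V)\geq h/(4R)$.
\end{proof}

We now turn to the global input. Let $Z$ be a smooth, geometrically irreducible affine curve over $K$, and let $\pi\colon Z\to\mathbb{A}^1$ be finite of degree $\delta$. Only finitely many pairs $(Z,\pi)$ will occur, and constants may depend on them. The affinoid $Z_R=\pi^{-1}(f^{-R}(B_0))$ is finite over $B_0$ via $\varphi=f^R\circ\pi$. For a union $U$ of connected components of $Z_R$, put
\[
\mu_Z(U)=\deg(\varphi|_U)/(\delta d^R).
\]
When $\pi$ is the identity of $\mathbb{A}^1$, this is $\mu(U)$. Let $d\tau$ be the Haar probability measure on $\Gal(\Kb/K)$. It is important that the set $A$ below need not be Galois stable.

\begin{lem}\label{lem:equi}
Let $U$ be a union of components of $Z_R$, let $n\geq0$, and let $A\subset\pi^{-1}(f^{-n}(\alpha))$ be a set of $M\geq1$ points. Then
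\[
\int\left|\frac{\#(\tau A\cap U)}{M}-\mu_Z(U)\right|d\tau\leq Cd^RM^{-1/4}.
\]
\end{lem}

\begin{proof}
We may assume that $d^R\leq\sqrt{M/\delta}$, since otherwise the bound is trivial. Define $\nu$ by $d^\nu\leq\sqrt{M/\delta}<d^{\nu+1}$. As $M\leq\delta d^n$, we have $R\leq\nu\leq n$. In particular $\tau A\subset Z_R$. Replacing $U$ by $Z_R\setminus U$ changes the sign of the difference, so it suffices to bound the integral of its positive part.

Write $y$ for the function $\pi$ and put $F=f^\nu(y)$. Fix a basis $\omega_1,\dots,\omega_\delta$ of $K[Z]$ over $K[y]$. By Riemann--Roch, the functions with poles bounded by $j\pi^*(\infty)$ take arbitrary values on $A$ once $j\delta\geq M+C$. Such a function has the form $\sum p_i(y)\omega_i$ with $\deg p_i\leq j+C$, as one sees by taking traces against the dual basis. Hence there is an integer $J=O(\sqrt M)$, with $\delta Jd^\nu\leq M+C\sqrt M$, such that the functions
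\[
\omega_i\,y^aF^b\qquad(1\leq i\leq\delta,\quad0\leq a<d^\nu,\quad0\leq b<J)
\]
span all functions on $A$. Choose $M$ of them, $s_1,\dots,s_M$, with
\[
\Delta=\det\big(s_i(z)\big)_{1\leq i\leq M,\ z\in A}\neq0.
\]

The set $O_f^-(\alpha)$ is bounded at every place of $K$, and it is integral outside a fixed finite set of places. The same holds for the values of the $\omega_i$ above it, because the $\omega_i$ are integral over $K[y]$. For $z\in\tau A$, both $y(z)$ and $F(z)$ lie in $O_f^-(\alpha)$. So the entries of $\tau\Delta$ are at most $\exp(C\sqrt M)$ at the places of a fixed finite set, and are integral elsewhere. The product formula gives
\begin{equation}\label{eq:product}
\int\log|\tau\Delta|\,d\tau\geq-CM^{3/2}.
\end{equation}

We now improve the upper bound at $v$. Give the $\Cv$-span $\mathcal{V}$ of the $s_i$ the maximum norm $\|\cdot\|$ in this basis. Put $u=\lceil M^{1/4}\rceil$, and let $\mathcal{W}$ be the subspace of those $s\in\mathcal{V}$ for which $s/F^{J+u}$ has no pole in $U$. The function $F=f^{\nu-R}\circ\varphi$ has $\delta d^\nu\mu_Z(U)$ zeros in $U$. So the codimension $\kappa$ of $\mathcal{W}$ satisfies
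\[
\kappa\leq(J+u)\delta d^\nu\mu_Z(U)\leq M\mu_Z(U)+CM^{3/4}.
\]

An analytic function on $U$ attains its maximum at a point where $|\varphi|=r$. Indeed, each coefficient of its characteristic polynomial over $B_0$ attains its maximum on the circle of radius $r$. At the points where $|\varphi|=r$, the value $\rho=|F|$ is constant, and $\log\rho\geq cd^{\nu-R}$ by \eqref{eq:escape}. At these points we also have $|s|\leq\|s\|\exp(C\sqrt M)\rho^J$ for $s\in\mathcal{V}$. Hence $|s/F^{J+u}|\leq\|s\|\exp(C\sqrt M)\rho^{-u}$ on all of $U$ for $s\in\mathcal{W}$. Since $|F|\leq r$ on $\tau A$, we obtain
\[
|s(z)|\leq\|s\|\exp(C\sqrt M)\,\rho^{-u}\qquad(s\in\mathcal{W},\ z\in\tau A\cap U).
\]

By Gaussian elimination with largest pivots, a unimodular change of basis of $\mathcal{V}$ puts $M-\kappa$ basis vectors in $\mathcal{W}$. Each term in the expansion of the determinant then contains at least $\#(\tau A\cap U)-\kappa$ of these small entries. Therefore
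\[
\log|\tau\Delta|\leq CM^{3/2}-u\log\rho\cdot\max\{0,\#(\tau A\cap U)-\kappa\}.
\]
Finally, $u\log\rho\geq cM^{3/4}d^{-R}$. By \eqref{eq:product}, the integral of $\max\{0,\#(\tau A\cap U)-\kappa\}$ is at most $Cd^RM^{3/4}$, and the lemma follows.
\end{proof}

Let $G=G_k$ be the Galois group of $f^k(x)-t$ over $\Kb(t)$. After enlarging $K$, it is also the Galois group over $K(t)$. Let $Y\to\mathbb{A}^1$ be the corresponding $G$-cover, with $Y$ smooth and affine. The roots $x_1,\dots,x_d$ of $f(x)-t$ are functions on $Y$, permuted transitively by $G$. If $\beta\in\Kb$ is not a critical value of $f^k$, then $\Gal(f^k(x)-\beta/K(\beta))$ is the decomposition group $\Gamma_\beta\subset G$ of a point of $Y$ above $\beta$.

Call such a $\beta$ \emph{deficient} if the largest normal subgroup of $G$ contained in $\Gamma_\beta$ fixes all of $x_1,\dots,x_d$. Note that $\beta$ is deficient if $f(x)-\beta$ has a root in $K(\beta)$, because then $\Gamma_\beta$ fixes some $x_i$.

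\begin{lem}\label{lem:deficient}
Let $\beta\in O_f^-(\alpha)$ be deficient, of degree $D$ over $K$. Let $H_1\subset H$ be a set of depth $R'\geq R$. Then the proportion of the conjugates of $\beta$ that lie in $H_1$ and are moved by $g$ is at least
\[
\mu(H_1)/|G|-Cd^{R'}D^{-1/4}.
\]
\end{lem}

\begin{proof}
Put $\Gamma=\Gamma_\beta$ and $Z=Y/\Gamma$, with its map $\pi$ to $\mathbb{A}^1$ of degree $\delta\leq|G|$. The curve $Z$ has a $K(\beta)$-point above $\beta$. Its Galois orbit $A$ maps bijectively to the set of conjugates of $\beta$.

Let $E$ be a disc of $H$. It contains no critical value of $f^k$. By Lemma \ref{lem:discs}(3), $f^{-k}(E)$ consists of $d^k$ discs, each mapping isomorphically to $E$. Away from the critical values, $Y$ is a component of a fibre power of $f^k$. So $Y$ splits over $E$ into sheets isomorphic to $E$, which $G$ permutes simply transitively. The sheets of $Z$ over $E$ are the $\Gamma$-orbits of these.

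We claim that $g$ moves some sheet of $Z$ over $E$. Fix a sheet $\Sigma$ of $Y$, and write $g\Sigma=\gamma\Sigma$ with $\gamma\in G$. As $g$ commutes with $G$, it sends $\Gamma\eta\Sigma$ to $\Gamma\eta\gamma\Sigma$ for each $\eta\in G$. If all these orbits are fixed, then $\gamma$ lies in every conjugate of $\Gamma$. Since $\beta$ is deficient, $\gamma$ then fixes every $x_i$, and
\[
g\big(x_i(\Sigma)\big)=x_i(\gamma\Sigma)=x_i(\Sigma).
\]
But the $x_i(\Sigma)$ are the discs over $E$, and $g$ moves one of them. This proves the claim.

Choose a moved sheet over each disc of $H$, and let $U$ be the part of their union lying above $H_1$. Then $\mu_Z(U)=\mu(H_1)/\delta$. Every $z\in A\cap U$ is moved by $g$. So is $\pi(z)$, because $\pi$ is injective on $A$. Now apply Lemma \ref{lem:equi} to the Galois stable set $A$.
\end{proof}

The following statement is the heart of the paper. It does not require $f$ to be indecomposable.

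\begin{thm}\label{thm:key}
If $f$ has a mixed place, then only finitely many $\beta\in O_f^-(\alpha)$ are deficient.
\end{thm}

\begin{proof}
The set $O_f^-(\alpha)$ has bounded height. By Northcott's theorem, it suffices to derive a contradiction from a deficient $\beta$ for which $L=\log[K(\beta):K]$ is sufficiently large.

Choose $N$ with $f^N(\beta)=\alpha$. For $0\leq n\leq N$ put $\beta_n=f^{N-n}(\beta)$ and $D_n=[K(\beta_n):K]$. Each $D_n/D_{n-1}$ is an integer between $1$ and $d$. Call $n$ a \emph{growth index} if $D_n>D_{n-1}$. There are at most $L/\log2$ growth indices, and $N\geq L/\log d$.

We regard $X_n=\tau\beta_n$ as a random variable on $\Gal(\Kb/K)$, and write $\PP$ for Haar measure. Let $j\leq n$, and let $A$ be the set of conjugates of $\beta_n$ over $K(\beta_j)$. Given $X_j=\tau\beta_j$, the point $X_n$ is uniformly distributed on $\tau A$. So Lemma \ref{lem:equi} on $\mathbb{A}^1$ shows that, for every set $U$ of depth $R'$ and every event $\mathcal{F}$ determined by $X_j$,
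\begin{equation}\label{eq:relative}
\big|\PP(X_n\in U,\ \mathcal{F})-\mu(U)\PP(\mathcal{F})\big|\leq Cd^{R'}(D_j/D_n)^{1/4}.
\end{equation}

Let $s=\lceil\Lambda\log L\rceil$, where $\Lambda$ is a large constant. Take $g$, $R$, $H$, $H^+$, $H'$ and $h$ from Lemmas \ref{lem:inertia} and \ref{lem:thin}. Let $T$ be the least $n$ with $gX_n\neq X_n$, and put $T=\infty$ if there is none. Thus $T\leq n$ if and only if $g$ moves $X_n$. If $T$ is finite, then it is a growth index.

We first bound $\PP(T\leq N)$. Put $s'=\lfloor s/(8\log_2d)\rfloor$ and suppose that $T=j$. By Lemma \ref{lem:inertia}(2) we have $D_j>2^s$, and so $j\geq s'$. The distinct points $X_j$ and $gX_j$ have the same image under $f$, and they lie in the same disc of depth $s'$. This disc therefore contains a critical point. By \eqref{eq:relative} with trivial conditioning,
\[
\PP(T=j)\leq C\theta^{s'}+Cd^{s'}2^{-s/4}\leq Ce^{-cs}.
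\]
We fix $\Lambda$ so large that this bound and $h$ are both at most $L^{-2}$. From now on, constants may depend on $\Lambda$. Summing over the growth indices, and recalling Lemma \ref{lem:thin}, we have
\begin{equation}\label{eq:sizes}
\PP(T\leq N)=O(1/L),\qquad L^{-C}\leq h\leq L^{-2},\qquad R=O(\log L).
\end{equation}

Put
\[
Q=\exp\big((\log L)^2\big),\qquad W=\lceil(\log L)^4\rceil.
\]
Call a quantity \emph{negligible} if it is eventually smaller than every fixed negative power of $L$. Negligible quantities are $o(h^2)$. Call $n$ \emph{late} if $D_n\geq e^{L/2}$. Every $n\geq N-W$ is late, and every late $n$ exceeds $2R+W$. We record four facts.
\begin{enumerate}
\item[(a)] If $n$ is late and $U$ has depth at most $2R+W$, then $\PP(X_n\in U)-\mu(U)$ is negligible. This is \eqref{eq:relative} with $j=0$.
\item[(b)] If $D_n\geq QD_j$, then $\PP(X_n\in H,\ T\leq j)=O(h/L)$. This follows from \eqref{eq:relative} and \eqref{eq:sizes}, since $d^RQ^{-1/4}$ is negligible.
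\item[(c)] If $T=j$ and $j-1$ is late, then $X_{j-1}\in H^+$. This is \eqref{eq:trigger}.
\item[(d)] If $n$ is late, $\beta_n$ is deficient, and $H_1$ is $H$ or $H'$, then
\[
\PP(X_n\in H_1,\ T\leq n)\geq\mu(H_1)/(2|G|).
\]
This follows from Lemma \ref{lem:deficient}, whose error term is negligible.
\end{enumerate}

\smallskip
\noindent\textbf{Step (1): $D_N\geq QD_{N-W}$.} Suppose not. Let $j_0$ be the largest index with $D_{j_0}\leq D_N/Q^2$. Then $D_{j_0}>D_N/(dQ^2)$. So $j_0$ is late, and $(j_0,N]$ contains at most $\log_2(dQ^2)$ growth indices. By (c) and (a), each of them is the value of $T$ with probability at most $3h$. Hence
\begin{equation}\label{eq:upper}
\PP(j_0<T\leq N)=O\big(h(\log L)^2\big).
\end{equation}

On the other hand, all but at most $\log_2Q$ of the indices $n\in[N-W,N)$ satisfy $D_{n+1}=D_n$. For each of these, $f(x)-\beta_n$ has a root in $K(\beta_n)$, and the degree of $\beta_n$ is too large for it to be a critical value of $f^k$. So $\beta_n$ is deficient. Choose $w=\lfloor W/(2R)\rfloor$ such indices, any two at least $R$ apart, and consider the events
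\[
\mathcal{E}_n=\{X_n\in H,\ j_0<T\leq n\}.
\]
Since $D_n>D_N/Q\geq QD_{j_0}$, facts (d) and (b) give $\PP(\mathcal{E}_n)\geq h/(3|G|)$. For chosen indices $n<n'$, the event $\mathcal{E}_n\cap\mathcal{E}_{n'}$ implies that $X_{n'}\in H\cap f^{-(n'-n)}H$. By (a) and Lemma \ref{lem:discs}(1), it has probability at most $2h^2$. As $wh\to0$, inclusion--exclusion yields
\[
\PP(j_0<T\leq N)\geq\frac{wh}{3|G|}-w^2h^2\geq c\,h(\log L)^3.
\]
This contradicts \eqref{eq:upper}.

\smallskip
\noindent\textbf{Step (2): the contradiction.} Since $\beta_N=\beta$ is deficient, (d) and Lemma \ref{lem:thin} give
\begin{equation}\label{eq:lower}
\PP(X_N\in H',\ T\leq N)\geq\frac{h}{8R|G|}.
\end{equation}
By Step (1) and (b), the part of this event where $T\leq N-W$ has probability $O(h/L)$. On the remaining part, (c) shows that $X_N\in f^{-i}(H^+)$ for $i=N-T+1\in[1,W]$. The definition of $H'$ forces $i>R$. By (a) and Lemma \ref{lem:discs}(1), this part has probability at most
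\[
\sum_{R<i\leq W}\PP\big(X_N\in H\cap f^{-i}(H^+)\big)\leq3Wh^2=O(h/L).
\]
So the left side of \eqref{eq:lower} is $O(h/L)$. This is impossible, since $R=O(\log L)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k=1$. Since $f$ is indecomposable, L\"uroth's theorem shows that $G_1$ is primitive. Hence its nontrivial normal subgroups are transitive. By Theorem \ref{thm:key}, $\Gamma_\beta$ is transitive for all but finitely many $\beta\in O_f^-(\alpha)$, which is the first assertion.

If $\alpha$ is not periodic, then the sets $f^{-n}(\alpha)$ are pairwise disjoint. So for large $n$ they contain no exceptional $\beta$. By Capelli's lemma, $P\circ f$ is then irreducible for every irreducible factor $P$ of $f^n(x)-\alpha$. Thus the number of factors, counted with multiplicity, is eventually constant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Let $v$ be as in $(\ast)$, and let $\mathcal{O}$ be the closed unit disc in $\Cv$. Then $f$ maps $\mathcal{O}$ onto itself with degree $d-1\geq2$. The polynomial $f(x)-x$ has a root in $\mathcal{O}$, and this fixed point has integral multiplier.

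Suppose that $f$ has potentially good reduction. Then the points with bounded orbit form a closed disc, which $f$ maps onto itself with degree $d$. This disc contains $\mathcal{O}$, so it is centred at $0$ and has radius $\rho\geq1$. Its image has radius at least $\rho^{d-1}$. Hence $\rho=1$, and the degree is $d-1$, a contradiction. So $v$ is mixed.

If $f=f_1\circ f_2$ with degrees $d_1,d_2\geq2$, then the degree of $f$ on $\mathcal{O}$ is $m_1m_2$ for some $m_i\leq d_i$. Such a product is either $d$ or at most $d-2$. Hence $f$ is indecomposable, and Theorem \ref{thm:main} applies over $K(\alpha)$.

Finally, consider a prime $\mathfrak{p}$ of $K$ of residue characteristic greater than $d$. The conditions $a_d\in\mathfrak{p}$ and $a_{d-1}\notin\mathfrak{p}$ hold with density $(N\mathfrak{p}-1)/N\mathfrak{p}^2$. These conditions are independent for any finite set of primes, and the sum of their densities diverges. So the polynomials failing $(\ast)$ have density zero.
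\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:integral}]
Sookdeo \cite[Theorems 2.5 and 2.6]{Soo} proved that $O_f^-(\alpha)\cap\mathcal{O}_{S,\gamma}$ is finite whenever $(f,\alpha)$ is eventually stable and $\gamma$ is not preperiodic; see \cite[Theorem 3.1]{JL} for this formulation. This settles the case of non-periodic $\alpha$. For periodic $\alpha$ we argue as in \cite{JL}. The set $O_f^-(\alpha)$ is the union of the cycle of $\alpha$ and the backward orbits of finitely many non-periodic points. After enlarging $K$, the first case applies to each of these points.
\end{proof}

\section{Galois Groups}

In this section $f$ satisfies $(\ast)$ at $v$. We first compute the geometric groups, by a standard argument; compare \cite{JKMT,Odo}.

\begin{lem}\label{lem:wreath}
We have $G_n=[S_d]^n$ for all $n\geq1$.
\end{lem}

\begin{proof}
By the Newton polygon of $f'$, exactly one critical point $\zeta$ is not $v$-integral. It is simple, and $|\zeta|=|a_d|^{-1}$. From $f'(\zeta)=0$ we see that $a_d\zeta+a_{d-1}$ is congruent to the unit $a_{d-1}/d$. Hence $|f(\zeta)|=|\zeta|^{d-1}>|\zeta|$. Moreover, $|f(z)|>|z|$ whenever $|z|>|\zeta|$. So $|f^n(\zeta)|$ increases strictly, while the other critical orbits stay integral.

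It follows that $\zeta$ is the only critical point of $f^n$ above $f^n(\zeta)$, that it is simple, and that $f^n(\zeta)$ is not a critical value of $f^{n-1}$. Inertia at $t=f^n(\zeta)$ therefore gives a transposition in the kernel of $G_n\to G_{n-1}$.

The group $G_1$ is primitive and contains a transposition, so it is $S_d$. For $n>1$, the stabilizer of a root $u$ of $f^{n-1}(x)-t$ induces $G_1=S_d$ on $f^{-1}(u)$, and $G_n$ permutes these roots transitively. Hence the conjugates of our transposition generate $S_d^{\,d^{n-1}}$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Apply Theorem \ref{thm:key} to $G_{k+1}=[S_d]^k\wr S_d$. For all but finitely many $\beta\in O_f^-(\alpha)$, the Galois group of $f^{k+1}(x)-f(\beta)$ over $K(f(\beta))$ contains a normal subgroup $\mathcal{N}$ of $G_{k+1}$ with nontrivial image in $S_d$. This image is transitive, so some $\gamma\in\mathcal{N}$ moves $\beta$.

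Let $\eta\in G_{k+1}$ act as an arbitrary element of $[S_d]^k$ on the branch above $\beta$, and trivially elsewhere. Then $\gamma\eta^{-1}\gamma^{-1}$ acts only on the branch above $\gamma\beta$. So the commutator $\eta\gamma\eta^{-1}\gamma^{-1}\in\mathcal{N}$ fixes $\beta$ and acts as $\eta$ above it. Hence $\Gal(f^k(x)-\beta/K(\beta))$ is all of $[S_d]^k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:primes}]
Let $\epsilon_k$ be the proportion of elements of $[S_d]^k$ that fix one of the $d^k$ leaves. Odoni \cite{Odo} proved that $\epsilon_k\to0$. By Corollary \ref{cor:density}, the number of irreducible factors of $f^n(x)-\alpha$ is bounded by some $M$ independent of $n$.

Fix $k$. Since $\alpha$ is not periodic, we can choose $n_0$ so that the conclusion of Theorem \ref{thm:galois} holds for every $\beta\in f^{-n_0}(\alpha)$. Choose one root $\beta_i$ of each irreducible factor of $f^{n_0}(x)-\alpha$.

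For all but finitely many $\mathfrak{q}\in\mathcal{P}(f,\alpha,b)$, we have $f^n(b)\equiv\alpha\pmod{\mathfrak{q}}$ with $n\geq n_0+k$. Then $f^{n-n_0}(b)$ is a root modulo $\mathfrak{q}$ of one of these factors. After discarding finitely many more $\mathfrak{q}$, we obtain a prime of some $K(\beta_i)$ above $\mathfrak{q}$, of the same norm, modulo which $f^k(x)-\beta_i$ has the root $f^{n-n_0-k}(b)$.

By Chebotarev's theorem, $K(\beta_i)$ has $(\epsilon_k+o(1))X/\log X$ primes of norm at most $X$ modulo which $f^k(x)-\beta_i$ has a root. So $\mathcal{P}(f,\alpha,b)$ has upper density at most $M\epsilon_k$. Now let $k\to\infty$.
\end{proof}

\end{document}
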